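\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{PROPOSITION}
\newtheorem{theorem}{THEOREM}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Formation of Singularities in\\ Confined Potential Flow and in\\
Periodic Plane Flow with Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A gas shut in a closed vessel cannot radiate its sound away, and one
expects its motion to become singular. In one space dimension this is
well understood. By the work of Lax \cite{L}, completed for large data by
Chen, Pan and Zhu \cite{CPZ}, every nonconstant periodic flow of an
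isentropic polytropic gas breaks down in finite time. The proofs use
Riemann invariants, which are not available in higher dimensions.

The general blowup theorems in several dimensions concern a gas in the
whole space. Sideris's method of averaged quantities \cite{Si} uses a
surrounding region at rest, and that of Makino, Ukai and Kawashima
\cite{MUK} a surrounding vacuum. Klainerman, Wang, Yang and Yu
\cite{KWYY}, building on \cite{CM}, have recently shown that every
nontrivial irrotational, compactly supported perturbation of a constant
state in $\RR^3$ produces a shock at small amplitude. Their analysis
takes place near the outgoing front. On a torus or in a vessel there is
in general neither a quiet exterior nor an outgoing front. The singular
solutions known there have data of a special form: symmetric data,
transplanted localized data, perturbations of a plane compression wave
\cite{LS,SV}, or perturbations of an imploding profile \cite{CGSS}. To
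our knowledge it has remained open whether the size of the data alone can
force a confined flow to break down.

We show that for potential flow it does. On any flat torus, and in any
smooth convex vessel, \emph{every} potential flow whose energy exceeds an
explicit multiple of the energy of the gas at rest has a finite life-span
(Theorem~\ref{th:main}). For air, a root-mean-square Mach number of $6$
is enough. On the torus we also find the exact asymptotic life-span at
large amplitude, for every profile (Theorem~\ref{th:sharp}). If the
vessel shrinks at a constant rate, and the adiabatic exponent is below
the monatomic value, no largeness is needed: every potential flow other
than the uniform one breaks down before the vessel has collapsed
(Theorem~\ref{th:comp}). Finally, on a two-dimensional torus the
large-energy result persists with vorticity, which may be as large as a
power of the energy (Theorem~\ref{th:vort}).

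The proofs set two estimates against each other. The first comes from the
principle of least action, and says that a smooth confined potential flow
must keep a fixed fraction of its energy in internal form. The second
says that a gas of large energy cannot do so. It is a version, on a
finite time interval, of Serre's compensated integrability estimate
\cite{Se}, and like his it rests on optimal transport. We obtain it from
a differential inequality in the manner of \cite{Si}, with the moment of
inertia replaced by the cost of transporting the gas to uniform density.
The method does not identify the type of the singularity, and it leaves
open the case of small energy in a fixed vessel.

\section{Potential Flow in a Closed Vessel}

Let $\Om$ be either a flat torus $\RR^d/\Gamma$ or a bounded convex
domain in $\RR^d$ with smooth boundary and outer normal $\nu$. We denote
by $\dist$ the flat distance on $\Om$, by $D$ the diameter, and by
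$\av{f}$ the mean value of $f$ over $\Om$. The isentropic Euler equations
are
\begin{equation}\label{euler}
\p_t\rho+\nabla\cdot(\rho u)=0,\qquad
\p_t u+u\cdot\nabla u+\nabla h=0,
\end{equation}
with $u\cdot\nu=0$ on $\p\Om$. The pressure and the enthalpy are
\[
p=\frac{A}{\ga}\rho^\ga,\qquad h=\frac{A}{\ga-1}\rho^{\ga-1},\qquad \ga>1,
\]
so that $\rho\nabla h=\nabla p$. We choose the unit of mass so that
$\av{\rho}=1$. Then $\sqrt A$ is the speed of sound in the gas at rest.
Throughout,
\[
\theta:=d(\ga-1).
\]

A \emph{smooth solution} is one that is $C^\infty$ up to the boundary and
has $\rho>0$. Its data are $(\rho_0,u_0)$, and its life-span $T^*$ is the
supremum of the times up to which it exists. On the torus, $T^*<\infty$
implies that the first derivatives of $(\rho,u)$ are unbounded as
$t\to T^*$ \cite{Ma}. We write $X(t,a)$ for the position of the particle
that starts at $a$. The map $X(t,\cdot)$ carries $\rho_0\,dx$ to
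$\rho(t)\,dx$.

The kinetic energy, the internal energy and the energy of the gas at rest
are
\[
K=\tfrac12\av{\rho|u|^2},\qquad
U=\frac{\av{p}}{\ga-1}=\frac{\av{\rho h}}{\ga},\qquad
\bar E=\frac{A}{\ga(\ga-1)}.
\]
We have $U=\bar E\av{\rho^\ga}\geq\bar E$, with equality only if
$\rho\equiv1$. The coefficient $A$ is a positive constant, and so
$E=K+U$ is conserved. In Propositions~\ref{pr:action}
and~\ref{pr:pressure} and in \eqref{jensen}, however, we allow $A$ to be
a smooth positive function of $t$, as this will be needed in
Section~\ref{sec:comp}.

Our first assumption on the data is
\begin{itemize}
\item[\bf(D1)] $u_0=\nabla\phi_0$ for a smooth function $\phi_0$ on $\Om$.
\end{itemize}
In a convex domain this just says that $u_0$ is irrotational. On the
torus, any irrotational $u_0$ satisfies it after the Galilean
transformation that makes $\av{u_0}=0$.

\begin{prop}\label{pr:action}
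For a smooth solution on $[0,T]$ satisfying {\bf(D1)}, and for all
$a,b\in\Om$,
\begin{equation}\label{point}
\phi_0(a)+\int_0^T\Big(\frac{|u|^2}2-h\Big)(t,X(t,a))\,dt
\leq\phi_0(b)+\frac{\dist(X(T,a),b)^2}{2T}.
\end{equation}
In particular,
\begin{equation}\label{action}
\int_0^T(K-\ga U)\,dt\leq\frac{D^2}{2T}.
\end{equation}
\end{prop}

\begin{proof}
The flow stays irrotational, so $\p_tu=-\nabla(\frac12|u|^2+h)$. Hence
$u=\nabla\phi$, where $\phi:=\phi_0-\int_0^t(\frac12|u|^2+h)\,dt'$. Along
any curve $Y(t)$,
\begin{equation}\label{curve}
\frac d{dt}\phi(t,Y)=\frac12|\dot Y|^2-\frac12|\dot Y-u|^2-h.
\end{equation}
Taking $Y=X(\cdot,a)$ shows that the left side of \eqref{point} equals
$\phi(T,X(T,a))$. Now take for $Y$ a shortest segment from $b$ to
$X(T,a)$, traversed at constant speed. Since $h>0$, we get \eqref{point}.
To obtain \eqref{action}, put $b=a$, multiply by $\rho_0(a)$ and average.
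\end{proof}

The next estimate does not require {\bf(D1)}. It should be compared with
the inequalities for periodic and convex domains in \cite{Se}.

\begin{prop}\label{pr:pressure}
Every smooth solution on $[0,T]$ satisfies
\begin{equation}\label{pressure}
\theta\int_0^T\bar E\av{\rho^{\ga+1/d}}\,dt
\leq\int_0^T(2K+\theta U)\,dt+D\sqrt{2K(0)}+D\sqrt{2K(T)}.
\end{equation}
\end{prop}

\begin{proof}
Let
\[
Q(t):=\inf_\pi\frac12\int\dist(x,y)^2\,d\pi(x,y)\leq\frac{D^2}2,
\]
where $\pi$ ranges over the measures on $\Om\times\Om$ with marginals
$\rho(t)\,dx/|\Om|$ and $dy/|\Om|$. Since $\sqrt{2Q}$ is a Wasserstein
distance, $Q$ is continuous by the triangle inequality.

Fix $t_0\in(0,T)$. We use the following facts, from \cite{B,Mc1} for a
domain and from \cite{Mc2,CMS} for a torus. There is a convex function
$\Psi$ on $\RR^d$ whose gradient carries $\rho(t_0)\,dx$ to $dx$ on
$\Om$, and
\[
Q(t_0)=\tfrac12\av{\rho(t_0)|x-\nabla\Psi|^2},\qquad
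\det\nabla^2\Psi=\rho(t_0)\quad\mbox{a.e. in }\Om.
\]
Here $\nabla^2\Psi$ is the absolutely continuous part of the Hessian. On
the torus $\Psi-|x|^2/2$ is periodic. For a domain, $\Psi$ can be chosen
so that $\nabla\Psi$ takes all its values in the closed convex hull of
$\Om$, which here is $\bar\Om$.

We argue as in the usual proof that the squared Wasserstein distance is
semiconcave \cite{AGS}. Let $Z(t,x)$ be the position at time $t$ of the
particle that is at $x$ at time $t_0$, lifted to $\RR^d$ in the periodic
case, and put
\[
q(t):=\tfrac12\av{\rho(t_0,x)\,|Z(t,x)-\nabla\Psi(x)|^2}.
\]
The pair $(Z(t,\cdot),\nabla\Psi)$ defines an admissible $\pi$ at time
$t$. Thus $Q\leq q$, with equality at $t_0$. At that time
\begin{equation}\label{qder}
|q'|=|\av{\rho u\cdot(x-\nabla\Psi)}|\leq D\sqrt{2K},\qquad
q''=2K+\av{\nabla p\cdot(\nabla\Psi-x)}.
\end{equation}
For a mollification $\Psi_\epsilon$ of $\Psi$ we have
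\begin{equation}\label{parts}
\int_\Om\nabla p\cdot(\nabla\Psi_\epsilon-x)
=\int_{\p\Om}p\,(\nabla\Psi_\epsilon-x)\cdot\nu
+\int_\Om p\,(d-\Delta\Psi_\epsilon).
\end{equation}
The boundary term is absent on the torus. In a convex domain it is
nonpositive, because $\nabla\Psi_\epsilon\in\bar\Om$. Moreover, as
measures on $\Om$,
\[
\Delta\Psi\geq\operatorname{tr}\nabla^2\Psi
\geq d\,(\det\nabla^2\Psi)^{1/d}=d\,\rho^{1/d}.
\]
Letting $\epsilon\to0$ and using Fatou's lemma, we find
$q''(t_0)\leq g(t_0)$, where
\[
g:=2K+d\av{p}-d\av{p\rho^{1/d}}
=2K+\theta U-\theta\bar E\av{\rho^{\ga+1/d}}.
\]

Let $H''=g$. Then $Q-H$ is concave. Otherwise, for some affine function
$l$ and some $\epsilon>0$, the function $Q-H-l-\epsilon t^2$ would have a
local minimum at an interior point $t_0$. So would $q-H-l-\epsilon t^2$,
whose second derivative at $t_0$ is negative. It follows that $Q$ is
differentiable almost everywhere, and that
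\[
Q'(t_2)-Q'(t_1)\leq\int_{t_1}^{t_2}g\,dt
\]
for points of differentiability $t_1<t_2$. At such points $Q'$ agrees
with the derivative of the touching function $q$, so
$|Q'|\leq D\sqrt{2K}$ by \eqref{qder}. Letting $t_1\to0$ and $t_2\to T$
gives \eqref{pressure}.
\end{proof}

Jensen's inequality for the probability measure $\rho\,dx/|\Om|$ gives
$\av{\rho^{\ga+1/d}}\geq\av{\rho^\ga}^{1+1/\theta}$. Therefore
\begin{equation}\label{jensen}
\theta\int_0^TU\Big[\Big(\frac U{\bar E}\Big)^{1/\theta}-1\Big]dt
\leq2\int_0^TK\,dt+D\sqrt{2K(0)}+D\sqrt{2K(T)}.
\end{equation}

We now take $A$ constant and combine the two estimates. Let $0<T<T^*$,
and set
\[
\mu:=\frac1{ET}\int_0^TU\,dt\in(0,1],\qquad s:=\frac D{T\sqrt{2E}}.
\]
Divide \eqref{jensen} by $ET$, use $K=E-U\leq E$, and apply Jensen's
inequality in time. This gives
$\theta\mu[(\mu E/\bar E)^{1/\theta}-1]\leq2(1-\mu)+4s$, that is,
\begin{equation}\label{upper}
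\frac E{\bar E}\leq\frac1\mu
\Big(1+\frac{2(1-\mu)+4s}{\theta\mu}\Big)^\theta.
\end{equation}
On the other hand, \eqref{action} divided by $ET$ reads
\begin{equation}\label{lower}
\mu\geq\frac{1-s^2}{1+\ga}.
\end{equation}
The right side of \eqref{upper} decreases with $\mu$. Hence, if $s<1$,
\begin{equation}\label{deff}
\frac E{\bar E}\leq f(s):=\frac{1+\ga}{1-s^2}
\Big(1+\frac{2(\ga+s^2)+4(1+\ga)s}{\theta(1-s^2)}\Big)^\theta.
\end{equation}
The function $f$ increases strictly on $[0,1)$ and tends to infinity at
$1$. Our second assumption is that $E/\bar E>f(0)$:
\begin{itemize}
\item[\bf(D2)] $\displaystyle
E>(1+\ga)\Big(1+\frac{2\ga}\theta\Big)^\theta\bar E$.
\end{itemize}
There is then a unique $s_0\in(0,1)$ with $f(s_0)=E/\bar E$, and
\eqref{deff} forces $s\geq s_0$ for every $T<T^*$. This establishes

\begin{theorem}\label{th:main}
Let $\ga>1$, and let $\Om$ be a flat torus or a smooth bounded convex
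domain, of any dimension. Every smooth solution of \eqref{euler} whose
data satisfy {\bf(D1)} and {\bf(D2)} has a finite life-span, and
\[
T^*\leq\frac D{s_0\sqrt{2E}},\qquad s_0=f^{-1}(E/\bar E).
\]
\end{theorem}

\begin{remark}
The constant in {\bf(D2)} does not depend on the vessel. It is less than
$10.2$ for air ($d=3$, $\ga=7/5$), less than $19$ for a monatomic gas
($d=3$, $\ga=5/3$), and equal to $27$ for shallow water ($d=2$, $\ga=2$).
In terms of the root-mean-square Mach number
$\mathcal M=(\av{\rho_0|u_0|^2}/A)^{1/2}$ we have
\[
E/\bar E\geq1+\tfrac12\ga(\ga-1)\mathcal M^2,
\]
so $\mathcal M\geq6$ suffices in all three cases, whatever the density.
The theorem also covers a gas released from rest, once $\av{\rho_0^\ga}$
exceeds the same constant. Assumption {\bf(D1)} cannot simply be dropped:
on the standard torus the shear flows $\rho=1$, $u=u_1(x_2)e_1$ are
steady and have arbitrarily large energy.
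\end{remark}

\begin{remark}
Convexity is needed only for the explicit constant. Let $\Om$ be any
smooth bounded connected domain, and let $D$ be its diameter for the
length of paths in $\Om$. Proposition~\ref{pr:action} holds with this
distance. In Proposition~\ref{pr:pressure} we keep the Euclidean
distance, and bound the boundary term in \eqref{parts} by
$D\int_{\p\Om}p$. For a smooth vector field $W$ with $W\cdot\nu=1$ on
$\p\Om$,
\[
\frac d{dt}\int_\Om\rho u\cdot W
=\int_\Om\big(\rho u_iu_j\p_iW_j+p\,\nabla\cdot W\big)-\int_{\p\Om}p,
\]
so $\int_0^T\!\int_{\p\Om}p\leq C(ET+\sqrt E)$. For $s=1/2$ this adds only
a constant $C(\ga,\Om)$ to the numerator in \eqref{upper}. Hence there is
$C'(\ga,\Om)$ such that {\bf(D1)} and $E>C'\bar E$ imply
$T^*\leq2D/\sqrt{2E}$.
\end{remark}

For a fixed profile we can determine the life-span to leading order. Let
$\varphi$ be a nonconstant smooth function on a torus, and define
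$\tau_*\in(0,\infty)$ by
\[
\frac1{\tau_*}=\max_{x\in\Om,\ |e|=1}\big(-\p_e^2\varphi(x)\big).
\]
This is the time at which free particles with velocity $\nabla\varphi$
form their first caustic. We assume nothing about the nature of that
caustic.

\begin{theorem}\label{th:sharp}
Let $\Om$ be a flat torus. Fix $A$, a smooth $\rho_0>0$ and a nonconstant
smooth $\varphi$. The life-span $T^*_\lambda$ of the solution with data
$(\rho_0,\lambda\nabla\varphi)$ satisfies
\[
\lim_{\lambda\to\infty}\lambda T^*_\lambda=\tau_*.
\]
\end{theorem}

\begin{proof}
Let $\tau>\tau_*$. By Taylor's formula there are a vector $\xi$, a number
$\delta>0$ and a nonempty open set $B$ such that
\[
\varphi(a)-\frac{\varphi(a+\xi)+\varphi(a-\xi)}2-\frac{|\xi|^2}{2\tau}
\geq\delta\qquad\mbox{for }a\in B.
\]
Suppose that $T:=\tau/\lambda<T^*_\lambda$. Lift the trajectories to
$\RR^d$ and write $X=X(T,a)$. In \eqref{point}, the integral of $|u|^2/2$
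is at least $|X-a|^2/(2T)$, while $\dist(X,b)\leq|X-b|$. Take
$b=a\pm\xi$ and average the two inequalities. The mean of the two values
of $|X-b|^2$ is $|X-a|^2+|\xi|^2$, so $X$ drops out:
\[
\int_0^Th(t,X(t,a))\,dt\geq\lambda\delta\qquad\mbox{for }a\in B.
\]
Thus $\ga\int_0^TU\,dt\geq\lambda\delta\av{\rho_0\mathbf 1_B}$. For large
$\lambda$ the energy $E$ is comparable to $\lambda^2$. Hence $\mu$ is
bounded below and $s$ is bounded above, independently of $\lambda$. By
\eqref{upper}, $E/\bar E$ is then bounded, which is false for large
$\lambda$. This shows that $\limsup\lambda T^*_\lambda\leq\tau_*$.

The lower bound is standard. As in \cite{MUK}, put
$w=\frac{2\sqrt A}{(\ga-1)\lambda}\rho^{(\ga-1)/2}$ and $v=u/\lambda$,
and use $\lambda t$ as the time. Then
\[
\p_tw+v\cdot\nabla w+\tfrac{\ga-1}2\,w\,\nabla\cdot v=0,\qquad
\p_tv+v\cdot\nabla v+\tfrac{\ga-1}2\,w\nabla w=0.
\]
This system is symmetric hyperbolic and does not contain $\lambda$. Its
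solution with data $(0,\nabla\varphi)$ describes free particles, and is
smooth on $[0,\tau]$ for every $\tau<\tau_*$. Let $y$ be the $H^k$ norm,
$k>1+d/2$, of the difference between $(w,v)$ and that solution. The
energy estimate gives $y'\leq C_\tau(y+y^2)$, and $y(0)=O(1/\lambda)$.
For large $\lambda$, therefore, $(w,v)$ exists on $[0,\tau]$, and $w$
stays positive by the first equation.
\end{proof}

\begin{remark}
Since $s_0\to1$ as $E/\bar E\to\infty$, Theorem~\ref{th:main} gives
$T^*\sqrt{2E}\leq D+o(1)$, uniformly over all potential flows. On a torus
the constant $D$ is optimal. Indeed, a fine mollification $\varphi$ of
$-\frac12\dist(x,0)^2$ has $\nabla^2\varphi\geq-I$, so $\tau_*\geq1$, and
$\max|\nabla\varphi|$ is close to $D$. Concentrate $\rho_0$ near a point
where this maximum is attained, and apply Theorem~\ref{th:sharp}.
\end{remark}

\section{Gas under Uniform Compression}\label{sec:comp}

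The Euler equations have the exact solution
\begin{equation}\label{uniform}
\rho=(1-t)^{-d},\qquad u=-\frac x{1-t},\qquad0\leq t<1.
\end{equation}
It describes a gas in the vessel $(1-t)\Om$, whose walls move at constant
velocity. We consider all other flows in this vessel. For a convex domain
$\Om$ the boundary condition is that $u+x/(1-t)$ be tangent to the wall.
For $\Om=\RR^d/\Gamma$ we require instead that $\rho$ and $u+x/(1-t)$ be
periodic with respect to $(1-t)\Gamma$. As before, $\av{\rho_0}=1$.

\begin{theorem}\label{th:comp}
Let $1<\ga<1+2/d$, and let $u_0=-x+\nabla\phi_0$ with $\phi_0$ a smooth
function on $\Om$. Unless $\rho_0\equiv1$ and $\nabla\phi_0\equiv0$, the
life-span satisfies $T^*<1$.
\end{theorem}

\begin{proof}
Suppose that the solution is smooth for $0\leq t<1$. We make the
classical projective change of variables
\[
\tau=\frac1{1-t},\qquad y=\tau x,\qquad
\rho=\tau^d\tilde\rho(\tau,y),\qquad u=\tau\tilde u(\tau,y)-y.
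\]
Along a particle path, $dy/d\tau=\tilde u$ and
$d^2x/dt^2=\tau^3\,d^2y/d\tau^2$. Also
$\nabla_x\rho^{\ga-1}=\tau^{1+\theta}\nabla_y\tilde\rho^{\ga-1}$, and
$\rho\,dx=\tilde\rho\,dy$. Hence $(\tilde\rho,\tilde u)$ solves
\eqref{euler} in the fixed vessel $\Om$ for $1\leq\tau<\infty$, with $A$
replaced by
\[
A\tau^{-m},\qquad m=2-\theta\in(0,2).
\]
It is a potential flow at all times. From now on $K$, $U$, $E$ and
$\bar E$ refer to this solution. They satisfy $E'=-mU/\tau$ and
$\bar E'=-m\bar E/\tau$, so the ratio $R=E/\bar E$ obeys
\begin{equation}\label{ratio}
R'=\frac{mK}{\tau\bar E}\geq0,\qquad R(1)>1.
\end{equation}
On an interval $[S,2S]$ both $E$ and $\bar E$ decrease, by a factor of at
most $4$. Since $m<2$, we also have
\begin{equation}\label{cross}
S^2E(S)\geq S^2\bar E(S)\to\infty\qquad\mbox{as }S\to\infty.
\end{equation}

We first show that $R$ is bounded. Put
$\mu=(SE(S))^{-1}\int_S^{2S}U\,d\tau$. Inequality \eqref{action} on
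$[S,2S]$ gives
\[
\frac14\leq(1+\ga)\mu+\frac{D^2}{2S^2E(S)},
\]
so $\mu$ is bounded below for large $S$. Inequality \eqref{jensen} on the
same interval, with Jensen's inequality in time, gives
\[
\theta\mu^{1+1/\theta}R(S)^{1/\theta}
\leq2+\theta+\frac{2\sqrt2\,D}{S\sqrt{E(S)}}.
\]
Thus $R$ is bounded.

By \eqref{ratio}, $K/(\tau\bar E)$ is now integrable on $[1,\infty)$, and
so $\int_S^{2S}K\,d\tau=o(S\bar E(S))$. We apply \eqref{jensen} once more,
this time with the convexity inequality
$\theta z(z^{1/\theta}-1)\geq z-1$ for $z=U/\bar E$. In view of
\eqref{cross} and the bound on $R$,
\[
\int_S^{2S}(E-\bar E)\,d\tau
\leq3\int_S^{2S}K\,d\tau+2D\sqrt{2E(S)}=o(S\bar E(S)).
\]
But by \eqref{ratio} the left side is at least
$\frac14(R(1)-1)S\bar E(S)$, a contradiction.
\end{proof}

\section{Periodic Plane Flow with Vorticity}

Let $\Om$ now be a two-dimensional flat torus. The vorticity
$\omega=\p_1u_2-\p_2u_1$ is a scalar, and $\omega/\rho$ is constant along
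particle paths. Thus
\begin{equation}\label{vort}
|\omega|\leq\kappa\rho,\qquad\kappa:=\max|\omega_0/\rho_0|.
\end{equation}
Particle paths no longer minimize the action, but \eqref{vort} lets us
estimate by how much they fail to do so. We work in the Galilean frame in
which $\av{u_0}=0$.

\begin{theorem}\label{th:vort}
For every $\ga>1$ there is $C_0=C_0(\ga,\Om)$ with the following
property. If
\[
E\geq C_0\bar E,\qquad
C_0\,\kappa\leq\sqrt E\,\Big(\frac{\bar E}E\Big)^{1/(4\ga-2)},
\]
then the smooth solution of \eqref{euler} has life-span
$T^*\leq C_0/\sqrt E$.
\end{theorem}

\begin{proof}
Rescaling time and velocity, we may assume that $E=1$. Put
\[
\Lambda:=\bar E^{-1/(4\ga-2)}\geq1.
\]
The hypotheses say that $\Lambda$ is large and $\kappa\Lambda$ is small.
Suppose that the solution is smooth on $[0,T]$, with $T\geq1$. Constants
$C$ depend only on $\ga$ and $\Om$. We fix $r_0>0$ less than half the
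injectivity radius of $\Om$.

\begin{itemize}
\item[(a)] \emph{Bounds on the density.} By \eqref{pressure},
$\int_0^T\av{\rho^{\ga+1/2}}\,dt\leq CT\Lambda^{4\ga-2}$. Jensen's
inequality for $\rho\,dx\,dt/(T|\Om|)$ then gives
$\int_0^T\av{\rho^{1+\alpha}}\,dt\leq CT\Lambda^{4\alpha}$ for
$0<\alpha\leq\ga-\frac12$. Taking $\alpha=\ga-1$ and $\alpha=\frac12$, we
get
\begin{equation}\label{dens}
\int_0^TU\,dt\leq CT\Lambda^{-2},\qquad
\int_0^T\av{\rho^{3/2}}\,dt\leq CT\Lambda^2.
\end{equation}
At each time $\av{\rho^\ga}\leq\Lambda^{4\ga-2}$. In the same way,
therefore,
\begin{equation}\label{beta}
\av{\rho^\beta}\leq\Lambda,\qquad
\beta:=1+\frac{\ga-1}{4\ga-2}<\min\{\ga,2\}.
\end{equation}

\item[(b)] \emph{The action identity.} Write $a^\perp=(-a_2,a_1)$. Let
$G$ be the Green function of $\Om$, so that $\Delta G=\delta_0-1/|\Om|$
and $G(z)-\frac1{2\pi}\log|z|$ is smooth near $0$. Decompose
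\[
u=\nabla\phi+\av u+\nabla^\perp G*\omega.
\]
The momentum equation is
$\p_tu+\omega u^\perp+\nabla(\frac12|u|^2+h)=0$. Taking its mean and
using \eqref{vort}, we find $|\av u|\leq\sqrt2\,\kappa t$. Taking its
divergence, and adding a function of $t$ to $\phi$, we find
\[
\p_t\phi+\tfrac12|u|^2+h
=\int_\Om\nabla^\perp G(x-z)\cdot u(z)\,\omega(z)\,dz.
\]
Thus \eqref{curve} is replaced by
\begin{equation}\label{curve2}
\frac d{dt}\phi(t,Y)
=\frac12|\dot Y|^2-\frac12|\dot Y-u|^2-h+F(t,Y,\dot Y),
\end{equation}
where
\[
F(t,x,\xi):=\int_\Om\nabla^\perp G(x-z)\cdot(u(z)-\xi)\,\omega(z)\,dz
-\av u\cdot\xi.
\]

\item[(c)] \emph{The error along particle paths.} Let $r=\dist(x,z)$ and
$w=u(x)-u(z)$. For $r<r_0$, let $w_\perp$ be the component of $w$
orthogonal to $x-z$. Then
\begin{equation}\label{kernel}
|\nabla^\perp G(x-z)\cdot w|
\leq C|w|+C\,\mathbf 1_{r<r_0}\frac{|w_\perp|}r.
\end{equation}
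The singular term is controlled by an interaction Morawetz estimate of
the kind used in \cite{CKSTT}. Let $\chi(z)$ be $\sqrt{\epsilon^2+|z|^2}$
times a fixed radial cutoff, equal to $1$ for $|z|\leq r_0$ and supported
in $|z|<2r_0$. The quantity
\[
I(t):=\iint\rho(x)\rho(z)\,\nabla\chi(x-z)\cdot w\,dx\,dz
\]
satisfies $|I|\leq C$ for $\epsilon\leq1$, and
\[
I'=\iint\rho(x)\rho(z)\,w_iw_j\p_i\p_j\chi(x-z)
+2\iint p(x)\rho(z)\,\Delta\chi(x-z).
\]
The region $r\geq r_0$ contributes at most $C(K+U)=C$ in absolute value.
For $r<r_0$ we have $\Delta\chi\geq0$ and
$w_iw_j\p_i\p_j\chi\geq|w_\perp|^2/\sqrt{\epsilon^2+r^2}$. Letting
$\epsilon\to0$,
\[
\int_0^T\!\!\iint_{r<r_0}\rho(x)\rho(z)\frac{|w_\perp|^2}r\leq CT.
\]
The Hardy--Littlewood--Sobolev inequality, Jensen's inequality and
\eqref{dens} give
\[
\int_0^T\!\!\iint\frac{\rho(x)\rho(z)}r
\leq C\int_0^T\av{\rho^{4/3}}^{3/2}\,dt
\leq C\int_0^T\av{\rho^{3/2}}\,dt\leq CT\Lambda^2.
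\]
We combine these two bounds by the Cauchy--Schwarz inequality. With
\eqref{vort}, \eqref{kernel} and the bound on $\av u$, we obtain
\begin{equation}\label{err}
\int_0^T\av{\rho\,|F(t,x,u)|}\,dt\leq C\kappa(\Lambda T+T^2).
\end{equation}

\item[(d)] \emph{The error along comparison paths.} We cannot estimate
$F$ along a single segment. We average over a bundle of paths instead, a
device from the regularity theory of Hamilton--Jacobi equations
\cite{CS}. Given two points of $\Om$, choose lifts $a,b$ with
$|b-a|\leq D$. For $|y|<r_0$ set
\[
Y_y(t)=a+\frac tT(b-a)+\sigma^{3/4}y,\qquad
\sigma=\frac tT\Big(1-\frac tT\Big).
\]
Then $|\dot Y_y|\leq CT^{-1}\sigma^{-1/4}$, so
$\int_0^T|\dot Y_y|^2\,dt\leq C/T$. Let $\mathbb E$ denote the mean over
$y$. At time $t$ the point $Y_y$ is uniformly distributed on a disk of
radius $\ell=r_0\sigma^{3/4}$ about $Y_0$, so
\[
\mathbb E\,|\nabla G(Y_y-z)|\leq\frac C{\ell+\dist(z,Y_0)}.
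\]
As a function of $z$, the right side is bounded by $C/\ell$. Its norm in
$L^{\beta'}$, where $\beta'=\beta/(\beta-1)>2$, is at most
$C\ell^{2/\beta'-1}$. Using \eqref{vort}, \eqref{beta} and
$\av{\rho|u|}\leq\sqrt2$ on the three terms of $F$, we get
\[
\mathbb E\,|F(t,Y_y,\dot Y_y)|\leq C\kappa\Big(\sigma^{-3/4}
+\frac\Lambda T\,\sigma^{-1+3/(2\beta')}+\sigma^{-1/4}\Big).
\]
All three powers of $\sigma$ are integrable. Integrating \eqref{curve2}
along $Y_y$ and taking the mean over $y$, we conclude that
\begin{equation}\label{osc}
\phi(T,b)-\phi(0,a)\leq\frac CT+C\kappa(T+\Lambda)
\qquad\mbox{for all }a,b\in\Om.
\end{equation}

\item[(e)] \emph{Conclusion.} Integrate \eqref{curve2} along $X(t,a)$,
apply \eqref{osc} with $b=X(T,a)$, and average against $\rho_0(a)$. By
\eqref{err},
\[
\int_0^T(K-\ga U)\,dt\leq\frac CT+C\kappa\Lambda T^2.
\]
Since $K-\ga U=1-(1+\ga)U$, it follows from \eqref{dens} that
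\[
1\leq C_1\big(\Lambda^{-2}+T^{-2}+\kappa\Lambda T\big)
\]
for some $C_1=C_1(\ga,\Om)\geq1$. Take $T=2\sqrt{C_1}$. If $C_0\geq T$ is
large enough, the hypotheses give $\Lambda^2\geq4C_1$ and
$\kappa\Lambda\leq1/(4C_1T)$. The right side is then at most $3/4$, which
is impossible. Hence $T^*\leq T\leq C_0$. \qedhere
\end{itemize}
\end{proof}

\begin{remark}
For fixed $A$ the theorem allows $\kappa$ to be a small multiple of
$E^{(\ga-1)/(2\ga-1)}$, which is $E^{1/3}$ for shallow water. In
particular, for any smooth $\rho_0>0$, any smooth vector field $v_0$ and
any nonconstant smooth $\varphi$, the solution with data
$(\rho_0,v_0+\lambda\nabla\varphi)$ breaks down once $\lambda$ is large.
So does every smooth solution with $C^1$-close data. Steady shear flows
have $\kappa$ of order $E^{1/2}$, so the exponent cannot be raised above
$1/2$. We do not know whether $1/2$ can be reached.
\end{remark}

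\end{document}
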